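\documentclass[twoside]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath, amssymb, amsthm}

\title{\textbf{Counting curves in hyperbolic groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\Out}{\textup{Out}}
\newcommand{\Aut}{\textup{Aut}}
\newcommand{\PMod}{\textup{PMod}}
\newcommand{\Dil}{\textup{Dil}}
\newcommand{\tw}{\textup{tw}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\mthu}{\mathfrak{m}_{\textup{Thu}}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
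\maketitle

\begin{abstract}
We extend Mirzakhani's curve counting theorem from surface groups to one-ended torsion-free hyperbolic groups. If the surfaces in the JSJ decomposition of $G$ are orientable, then the number of conjugacy classes of length at most $L$ in any $\Out(G)$-orbit is asymptotic to $cL^d$. The integer $d$ is read off from the JSJ decomposition, and the dependence of $c$ on the metric is given by a product formula. We also find the asymptotic number of outer automorphisms with Lipschitz constant at most $L$. Finally, we show that in any torsion-free hyperbolic group each orbit grows either at most polynomially or exponentially, and we determine which.
\end{abstract}

\section{Introduction}

Let $G$ be a non-cyclic torsion-free hyperbolic group. A \emph{curve} in $G$ is a non-trivial conjugacy class, and a \emph{multicurve} is a finite formal sum of curves with positive weights. Suppose that $G$ acts isometrically on a geodesic Gromov hyperbolic space $X$, and that an orbit map $g\mapsto go$ is a quasi-isometric embedding. We call
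\[\ell(g)=\lim_{n\to\infty}\tfrac1n\,d(o,g^no)\]
a \emph{length function} on $G$, and we extend it linearly to multicurves. Word metrics and convex cocompact actions on $\mathbb{H}^n$ give examples.

Suppose first that $G$ is the fundamental group of a compact orientable surface $\Sigma$ of genus $g$ with $n$ boundary components, other than a pair of pants. For hyperbolic length, Mirzakhani \cite{Mirz08,Mirz16} proved that every non-peripheral multicurve $\gamma_0$ satisfies
\begin{equation}
\lim_{L\to\infty}\frac{|\{\gamma\in\Gamma\cdot\gamma_0\mid\ell(\gamma)\leq L\}|}{L^{6g-6+2n}}=\cc^\Gamma(\gamma_0)\,\mthu(\{\ell\leq1\}).
\label{eq:mirz}
\end{equation}
Here $\Gamma$ is a finite-index subgroup of the mapping class group, $\mthu$ is the Thurston measure on the space $\ML(\Sigma)$ of measured laminations, and $\cc^\Gamma(\gamma_0)>0$ does not depend on the metric. This has been extended to other lengths by Erlandsson, Parlier and Souto \cite{EPS,ES}, to arcs by Bell \cite{Bell} and Trin \cite{Trin}, and to filling currents by Rafi and Souto \cite{RS}.

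All of these results concern a single surface, although the counting problem makes sense for the action of $\Out(G)$ on the curves of any hyperbolic group. In free groups of rank at least three the growth is exponential; see Puder and Wu \cite{PW}. For one-ended groups other than surface groups, the closest result we know is due to Dente-Byron and Perin \cite[Lemma 4.14]{DP}. It gives a polynomial upper bound for the orbit of a simple closed curve on a JSJ surface. In this paper we find exact asymptotics for every orbit, provided that the JSJ surfaces are orientable.

We work in a relative setting, which also covers surfaces with boundary and stabilisers of words in free groups. Let $\HH$ be a finite, possibly empty, set of curves, and let $\Out(G;\HH)$ be the group of outer automorphisms fixing each of them. We say that $G$ is \emph{one-ended relative to $\HH$} if it has no non-trivial free splitting in which all curves of $\HH$ are elliptic. In that case $G$ has a canonical JSJ decomposition, which we recall in Section \ref{sec:background}. Its vertices are of three kinds: \emph{cyclic} vertices $c$, carrying a group $\langle z_c\rangle$; \emph{hanging} vertices $v$, carrying a surface $\Sigma_v$ of genus $g_v$ with $n_v$ boundary components; and \emph{rigid} vertices. A finite-index subgroup $\Out^0$ of $\Out(G;\HH)$ acts trivially on the underlying graph and on the cyclic and rigid vertex groups.

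A multicurve $\gamma$ \emph{visits} $\Sigma_v$ if one of its components runs through $v$ or is a non-peripheral curve in $\Sigma_v$. For a cyclic vertex $c$, let $E_c$ be the set of edges at $c$. Form a graph with vertex set $E_c$ by joining two edges whenever a component of $\gamma$ enters $c$ along one and leaves along the other. Let $r_c(\gamma)$ be $|E_c|$ minus the number of components of this graph. Put
\[d(\gamma)=\sum_{v\text{ visited}}(6g_v-6+2n_v)+\sum_c r_c(\gamma),\qquad
\mm_\gamma(\ell)=\prod_{v\text{ visited}}\mthu^{\Sigma_v}(\{\ell\leq1\})\prod_c\ell(z_c)^{-r_c(\gamma)}.\]

\begin{theorem}
Let $G$ be one-ended relative to $\HH$, let $\Gamma\leq\Out(G;\HH)$ have finite index, and let $\ell$ be a length function. Let $\gamma_0$ be a multicurve which visits only orientable surfaces. Then the limit
\[\lim_{L\to\infty}\frac{|\{\gamma\in\Gamma\cdot\gamma_0\mid\ell(\gamma)\leq L\}|}{L^{d(\gamma_0)}}\]
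exists and is positive. If $\Gamma\leq\Out^0$, then it equals $\cc^\Gamma(\gamma_0)\,\mm_{\gamma_0}(\ell)$, where $\cc^\Gamma(\gamma_0)$ does not depend on $\ell$.
\label{th:curves}
\end{theorem}

In particular, the metric enters only through the hanging surfaces and the lengths of the $z_c$. The geometry of the rigid vertices does not affect the leading term.

\begin{example}
Glue $k\geq3$ surfaces of genus $h\geq1$, each with one boundary component, along their boundaries. The JSJ decomposition of the fundamental group has one cyclic vertex and $k$ hanging vertices. A curve which runs through exactly $j\geq2$ of the surfaces has $d=j(6h-4)+(j-1)$. A non-peripheral curve inside one of the surfaces has $d=6h-4$.
\end{example}

We can also count the automorphisms themselves. Given length functions $\ell$ and $\ell'$, let
\[\Dil(\varphi)=\sup_{g\neq1}\frac{\ell(\varphi(g))}{\ell'(g)}\]
be the Lipschitz constant of $\varphi\in\Out(G)$. Write $D$ and $\mm(\ell)$ for the expressions $d(\gamma)$ and $\mm_\gamma(\ell)$ obtained when all hanging vertices are visited and $r_c=|E_c|-1$ for all $c$.

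\begin{theorem}
Let $G$ be one-ended relative to $\HH$, with all hanging surfaces orientable, and let $\Gamma\leq\Out(G;\HH)$ have finite index. For any length functions $\ell$ and $\ell'$, the limit
\[\lim_{L\to\infty}\frac{|\{\varphi\in\Gamma\mid\Dil(\varphi)\leq L\}|}{L^D}\]
exists and is positive. If $\Gamma\leq\Out^0$, then it equals $\cc^\Gamma(\ell')\,\mm(\ell)$, where $\cc^\Gamma(\ell')$ does not depend on $\ell$.
\label{th:autos}
\end{theorem}

This is a lattice point count for the action of $\Out(G)$ on the space of metric structures of $G$ studied in \cite{OR}. For two hyperbolic metrics on a closed surface, $\log\Dil$ is Thurston's distance, and we recover the count of Rafi and Souto \cite{RS}. Their theorem is in turn the analogue of the count in \cite{ABEM} for the Teichm\"uller metric.

Our last result shows where polynomial growth ends.

\begin{theorem}
Let $G$ be any non-cyclic torsion-free hyperbolic group, $\ell$ a length function and $\gamma_0$ a curve. Let $N(L)=|\{\gamma\in\Out(G)\cdot\gamma_0\mid\ell(\gamma)\leq L\}|$.
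\begin{enumerate}
\item If $G$ is free of rank two, or if $\gamma_0$ lies in a one-ended free factor $H$ of $G$, then $N(L)$ is bounded by a polynomial. Moreover $N(L)\sim cL^d$ for some $c>0$ and some integer $d\geq0$, unless $\gamma_0$ visits a non-orientable hanging surface of $H$.
\item In all other cases there is $c>0$ such that $N(L)\geq e^{cL}$ for all large $L$.
\end{enumerate}
\label{th:dichotomy}
\end{theorem}

\begin{remark}
Orientability cannot be dropped from Theorem \ref{th:curves}. Gendulphe \cite{Gen} showed that the number of simple closed geodesics on a non-orientable surface is $o(L^{\dim\ML})$. In the non-orientable case we reduce the count to the individual surfaces (Proposition \ref{prop:reduction}), but we deduce only a polynomial upper bound. We do not treat groups with torsion, and we obtain no error terms.
\end{remark}

The surface case \eqref{eq:mirz} is an input to our proofs. A general curve in $G$ does not lie on a surface. It meets the hanging surfaces in arcs, and between consecutive arcs it winds around a cyclic vertex group. Following Bell \cite{Bell}, we replace each arc by a closed curve of about twice its length. The main difficulty is the winding. It contributes to the length at the same order as the arcs, and $\Out^0$ is an extension of the mapping class groups by the twists, rather than a product. We construct twist coordinates on $\Out^0$ in which the length of every multicurve is, up to a bounded error, a sum of surface terms and a seminorm of the twist (Proposition \ref{prop:coordinates}). A related boundedness statement for this extension was proved by Hadziosmanovic and Mangioni \cite{HM}.

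Section \ref{sec:background} collects the results we use. In Section \ref{sec:relating} we construct the twist coordinates, and in Section \ref{sec:counting} we prove Theorem \ref{th:curves}. Theorems \ref{th:autos} and \ref{th:dichotomy} are proved in Sections \ref{sec:autos} and \ref{sec:ends}.

\section{Background}
\label{sec:background}

Until Section \ref{sec:ends}, we assume that $G$ is one-ended relative to $\HH$. For a compact surface $\Sigma$ with $\chi(\Sigma)<0$, let $\PMod(\Sigma)\leq\Out(\pi_1\Sigma)$ be the group induced by the homeomorphisms which preserve each boundary component with its orientation, and which preserve the orientation of $\Sigma$ if it has one.

The following structure theorem is due to Sela \cite{Sela}, Bowditch \cite{Bow} and Levitt \cite{Lev}. The relative version is in Guirardel and Levitt \cite[Sections 3 and 4]{GL}. We regard surfaces with finite mapping class group as rigid.

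\begin{theorem}
There is a tree $T$ with a cocompact action of $G$, in which the curves of $\HH$ are elliptic, with the following properties.
\begin{enumerate}
\item Edge stabilisers are infinite cyclic. Each edge joins a cyclic vertex $c$, whose stabiliser $Z_c$ is a maximal cyclic subgroup, to a vertex $v$ whose stabiliser $G_v$ is non-cyclic and quasi-convex. Distinct cyclic vertices have distinct stabilisers.
\item Each non-cyclic vertex is rigid or hanging. If $v$ is hanging, then $G_v=\pi_1\Sigma_v$ for a compact surface with $\chi(\Sigma_v)<0$ and $\PMod(\Sigma_v)$ infinite, and the stabilisers of the edges at $v$ are boundary subgroups.
\item Each automorphism $\varphi$ fixing the curves of $\HH$ induces an automorphism of $T$ with $\varphi(gx)=\varphi(g)\varphi(x)$.
\item Let $\Out^0\leq\Out(G;\HH)$ consist of the classes which act trivially on $T/G$, act on each cyclic or rigid vertex group as conjugation by an element of $G$, and act on each hanging group by an element $\varphi_v$ of $\PMod(\Sigma_v)$. Then $\Out^0$ has finite index in $\Out(G;\HH)$. The homomorphism
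\[\Out^0\to\prod_v\PMod(\Sigma_v),\qquad\varphi\mapsto(\varphi_v),\]
where $v$ runs over the hanging vertices of $T/G$, has image of finite index.
\end{enumerate}
\label{th:jsj}
\end{theorem}

We write $\Aut^0$ for the preimage of $\Out^0$ in $\Aut(G)$. The stabiliser of an edge $e=(c,v)$ is $G_e=Z_c\cap G_v$. It determines $c$, because $Z_c$ is the only maximal cyclic subgroup containing it. This has two consequences. If $\varphi$ restricts to conjugation by $g$ on $G_v$, then $\varphi c=gc$ for every neighbour $c$ of $v$. If $v$ is hanging, then its neighbours correspond to distinct boundary lines of the universal cover $\widetilde\Sigma_v$.

Fix a representative of each orbit of vertices. Choose generators $z_c$ of the groups $Z_c$ so that $z_{gc}=gz_cg^{-1}$. Then $\varphi(z_c)=z_{\varphi c}$ for all $\varphi\in\Aut^0$. For a representative cyclic vertex $c$, we realise $E_c$ as a set of edges of $T$ at $c$, one from each $Z_c$-orbit. Put
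\[\Lambda=\bigoplus_c\ \Z^{E_c}/\Z(1,\dots,1),\]
where $c$ runs over the representative cyclic vertices.

Let $K$ be the kernel of the homomorphism in Theorem \ref{th:jsj}, and let $\kappa\in\Aut^0$ represent an element of $K$. On the stabiliser of each vertex $x$, the automorphism $\kappa$ is conjugation by some $g_x\in G$. The element $g_x$ is unique if $x$ is non-cyclic, and unique up to right multiplication by $Z_x$ if $x$ is cyclic. For $e=(c,v)\in E_c$, the element $g_c^{-1}g_v$ centralises $G_e$, so it equals $z_c^{n_e}$ for some $n_e\in\Z$. This defines $n(\kappa)=(n_e)\in\Lambda$, which depends only on the outer class of $\kappa$. The next lemma is the usual description of the group of twists \cite{Lev}.

\begin{lemma}
The map $n\colon K\to\Lambda$ is an isomorphism.
\label{lem:twists}
\end{lemma}
\begin{proof}
For a product $\kappa\kappa'$ we may use the conjugators $\kappa(g'_x)g_x$, which shows that $n$ is additive. The Dehn twist by $z_c$ about $e\in E_c$ lies in $K$ and maps to the basis vector of $e$, up to sign. Hence $n$ is surjective.

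For non-cyclic $v$ and $h\in G$ we have $g_{hv}=\kappa(h)g_vh^{-1}$. If $n(\kappa)=0$, this identity shows that $g_v=g_{v'}$ whenever $v$ and $v'$ have a common neighbour. Since $T$ is connected, $g_v$ is a constant $g$. The same identity then gives $\kappa(h)=ghg^{-1}$ for all $h$.
\end{proof}

Now fix a length function $\ell$, coming from an action on $X$, and identify $G$ with the orbit $Go$. Error terms $O(1)$ depend only on the action, on $T$ and on our fixed choices. Error terms $O_\gamma(1)$ may also depend on $\gamma$. We use basic hyperbolic geometry freely \cite{BH}. In particular, only finitely many curves have length below a given bound.

For a representative cyclic vertex $c$ and $g\in G$, let $A_{gc}$ be the coset $gZ_c$, viewed as a subset of $X$. Thus every cyclic vertex $c$ has a quasi-axis $A_c$, on which $Z_c$ acts simply transitively. Let $\pi_c$ denote nearest point projection to $A_c$. The sets $A_c$ are uniformly quasi-convex, and the groups $Z_c$ are distinct maximal cyclic subgroups lying in finitely many conjugacy classes. This gives the following standard facts.
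\begin{enumerate}
\item[(a)] For $x\in A_c$ and $m\in\Z$, we have $d(x,z_c^mx)=|m|\ell(z_c)+O(1)$.
\item[(b)] For $x\in X$ and $y\in A_c$, we have $d(x,y)=d(x,\pi_cx)+d(\pi_cx,y)+O(1)$. Also, $\pi_c$ increases distances by at most $O(1)$.
\item[(c)] If $c\neq c'$, then $\pi_c(A_{c'})$ has diameter $O(1)$.
\end{enumerate}

We will use the next observation twice.

\begin{lemma}
Let $H$ act on a geodesic space, and suppose that geodesics between points of $Ho$ stay within distance $Q$ of $Ho$. For $R>2Q$, let $S_R=\{s\in H\mid d(o,so)\leq R\}$. Then each $h\in H$ is a product of at most $d(o,ho)/(R-2Q)+1$ elements of $S_R$.
\label{lem:subdivide}
\end{lemma}
\begin{proof}
Cut $[o,ho]$ into segments of length at most $R-2Q$, and move each cut point to an orbit point within distance $Q$.
\end{proof}

On a surface, multicurves will be unoriented and non-peripheral, and we identify the $m$-th power of a curve with that curve given weight $m$. They are then geodesic currents.

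\begin{theorem}[{\cite[Theorem 9.1]{ES}, \cite[Theorem 1.5]{EPS}}]
Let $\Sigma$ be a compact orientable surface with $\chi(\Sigma)<0$, other than a pair of pants, and let $\Gamma\leq\PMod(\Sigma)$ have finite index. Then \eqref{eq:mirz} holds for every non-zero multicurve $\gamma_0$ and every positive, continuous, homogeneous function $\ell$ on the space of currents. The stable length of any discrete cocompact action of $\pi_1\Sigma$ on a geodesic space extends to such a function.
\label{th:ES}
\end{theorem}

The action of a hanging group on $X$ is usually not cocompact, so we need a small extension.

\begin{corollary}
For $\Sigma$ as in Theorem \ref{th:ES}, every length function on $\pi_1\Sigma$ extends to a positive, continuous, homogeneous function on currents. Hence it satisfies \eqref{eq:mirz}.
\label{cor:surface}
\end{corollary}
\begin{proof}
Apply Lemma \ref{lem:subdivide} to $H=\pi_1\Sigma$. Give the edges labelled $s$ in the Cayley graph for $S_R\setminus\{1\}$ the length $d(o,so)$. The action on this graph is discrete and cocompact, and its stable length $\ell_R$ satisfies $\ell\leq\ell_R\leq\frac{R}{R-2Q}\ell$. Weighted curves are dense in the space of currents. So the extensions of the $\ell_R$ converge locally uniformly as $R\to\infty$, and the limit is the required extension of $\ell$.
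\end{proof}

Since hanging groups are quasi-convex, a length function on $G$ restricts to a length function on each of them. This defines the factors $\mthu^{\Sigma_v}(\{\ell\leq1\})$ in the introduction.

\section{Curves}

\subsection{Relating curves, arcs and twists}
\label{sec:relating}

The group $G$ acts freely on ordered pairs of distinct cyclic vertices. We may therefore choose points $p(c,c')\in\pi_c(A_{c'})$ with $p(gc,gc')=gp(c,c')$. By (b) and (c),
\begin{equation}
d(p(c,c'),p(c',c))=d(A_c,A_{c'})+O(1).
\label{eq:bridge}
\end{equation}
For $c',c''\neq c$, define the \emph{twisting number} $\tw(c;c',c'')$ to be the integer $m$ such that $p(c,c'')=z_c^mp(c,c')$. It is $G$-invariant, and it satisfies
\begin{equation}
\tw(c;c',c''')=\tw(c;c',c'')+\tw(c;c'',c'''),\qquad\tw(c;c',z_c^mc')=m.
\label{eq:cocycle}
\end{equation}
Our first aim is to express the length of a curve through these quantities.

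\begin{lemma}
Let $c,c',c''$ be cyclic vertices with $c\in[c',c'']$. Then every geodesic from a point of $A_{c'}$ to a point of $A_{c''}$ passes within $O(1)$ of $A_c$.
\label{lem:separation}
\end{lemma}
\begin{proof}
The orbit $Go$ is quasi-convex. So there are $x_0,\dots,x_m\in G$ within $O(1)$ of the geodesic, with $x_0\in A_{c'}$ and $x_m\in A_{c''}$, such that each $x_j^{-1}x_{j+1}$ lies in a fixed finite set $S$. Fix a finite subtree $Y\subset T$ which contains the representative cyclic vertices and meets $sY$ for all $s\in S$. The union of the trees $x_jY$ is connected and contains $c'$ and $c''$. Hence $c\in x_jY$ for some $j$. Since $Y$ is finite, $x_j$ lies within $O(1)$ of $A_c=x_jA_{x_j^{-1}c}$.
\end{proof}

\begin{lemma}
Let $g$ act hyperbolically on $T$. Let $(c_i)_{i\in\Z}$ be the consecutive cyclic vertices on its axis, with $gc_i=c_{i+k}$ and $k\geq1$. Then
\[\ell(g)=\sum_{i=1}^k\Big(d(A_{c_{i-1}},A_{c_i})+\ell(z_{c_i})\,|\tw(c_i;c_{i-1},c_{i+1})|\Big)+k\cdot O(1).\]
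\label{lem:length}
\end{lemma}
\begin{proof}
Put $p_i=p(c_i,c_{i-1})$ and $q_i=p(c_i,c_{i+1})$, and fix $x\in A_{c_0}$. Let $i\geq1$. By Lemma \ref{lem:separation}, a geodesic from $x$ to $\pi_{c_i}(x)$ contains a point within $O(1)$ of $A_{c_{i-1}}$. That point also has $\pi_{c_i}(x)$ as a nearest point in $A_{c_i}$. So (b) and (c) show that $\pi_{c_i}(x)$ lies within $O(1)$ of $p_i$.

By Lemma \ref{lem:separation} again, a geodesic from $x$ to $p_{i+1}$ passes within $O(1)$ of some $w\in A_{c_i}$. Applying (b) to $x$ and to $p_{i+1}$, we get
\begin{align*}
d(x,p_{i+1})&=d(x,w)+d(w,p_{i+1})+O(1)\\
&=d(x,p_i)+d(p_i,w)+d(w,q_i)+d(q_i,p_{i+1})+O(1).
\end{align*}
The triangle inequality, used once for each direction of the estimate, now gives
\[d(x,p_{i+1})=d(x,p_i)+d(p_i,q_i)+d(q_i,p_{i+1})+O(1),\]
with an error independent of $i$ and $g$. Sum this over $1\leq i\leq mk$ and note that $p_{mk+1}=g^mp_1$. Dividing by $m$ and letting $m\to\infty$, we obtain the lemma from (a) and \eqref{eq:bridge}.
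\end{proof}

Next we treat the terms $d(A_{c_{i-1}},A_{c_i})$. For an edge $e=(c,v)$, let $b_e$ be the generator of $G_e$ which is a positive power of $z_c$. Then $\varphi(b_e)=b_{\varphi e}$ for all $\varphi\in\Aut^0$.

Consider distinct edges $e=(c,v)$ and $e'=(c',v)$ at a hanging vertex $v$. They determine two boundary lines of $\widetilde\Sigma_v$, and hence an arc $\alpha$ in $\Sigma_v$ with its endpoints on the boundary. The \emph{associated curve} is
\[\gamma_\alpha=b_eb_{e'}\in G_v.\]
Depending on orientations, it is either the curve used in \cite{Bell} or a figure eight in the same immersed pair of pants.

\begin{lemma}
The curve $\gamma_\alpha$ is non-peripheral in $\Sigma_v$, and $\ell(\gamma_\alpha)=2d(A_c,A_{c'})+O(1)$.
\label{lem:arc}
\end{lemma}
\begin{proof}
Write $b=b_e$ and $b'=b_{e'}$, and give $\Sigma_v$ a hyperbolic metric with geodesic boundary. The group $\langle b,b'\rangle$ is free of rank two and preserves the orientation of $\widetilde\Sigma_v$. Its convex core $P$ has $b$ and $b'$ as distinct boundary curves, so $P$ is a pair of pants. If $bb'$ were peripheral in $\Sigma_v$, it would be the third cuff of $P$, and $P$ would be a finite cover of $\Sigma_v$. By Euler characteristic $\Sigma_v$ would be a pair of pants. This is impossible, since $\PMod(\Sigma_v)$ is infinite.

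Put $p=p(c,c')$, $p'=p(c',c)$ and $\Delta=d(p,p')$. By (a), both $d(p,bp)$ and $d(p',b'p')$ are $O(1)$. Hence $\ell(bb')\leq d(p,bb'p)\leq2\Delta+O(1)$.

For the lower bound, we claim that the Gromov product $\rho=(p'\,|\,bp')_p$ is $O(1)$. By thinness of triangles, $b$ moves the point of $[p,p']$ at distance $\rho$ from $p$ by $O(1)$. This point is within $O(1)$ of some $y\in G$, and $d(y,A_c)\geq\rho-O(1)$. However, the elements $y\in G$ with $d(y,by)$ below a given bound form finitely many cosets of the centraliser $Z_c$ of $b$. They therefore lie within $O(1)$ of $A_c$, uniformly because there are finitely many orbits of edges. This proves the claim. Similarly $(p\,|\,b'p)_{p'}=O(1)$.

Let $w=bb'$, and consider the sequence $p,\ bp',\ wp,\ wbp',\ w^2p,\dots$. Consecutive points are at distance $\Delta+O(1)$, and the Gromov product at each point between its two neighbours is $O(1)$. If $\Delta$ exceeds a fixed constant, the local-to-global principle gives $d(p,w^mp)\geq m(2\Delta-O(1))$. So $\ell(w)\geq2\Delta-O(1)$, and this is trivial for smaller $\Delta$. We conclude by \eqref{eq:bridge}.
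\end{proof}

We now associate to each multicurve $\gamma$ in $G$ a multicurve $J_v(\gamma)$, possibly zero, on each hanging surface. The map $J_v$ is linear, so it suffices to define it on the class of an element $g$.
\begin{itemize}
\item If $g$ is hyperbolic in $T$, then each passage through a vertex of the orbit $Gv$ in one period of its axis gives an arc $\alpha$ in $\Sigma_v$. We let $J_v(g)$ be the sum of the curves $\frac12\gamma_\alpha$.
\item If $g$ is conjugate to a non-peripheral element of $G_v$, then it fixes a unique vertex of $T$, and so it defines a unique curve in $\Sigma_v$. We let $J_v(g)$ be that curve.
\item Otherwise, $J_v(g)=0$.
\end{itemize}
Thus $\gamma$ visits $\Sigma_v$ exactly when $J_v(\gamma)\neq0$. By construction,
\begin{equation}
J_v(\varphi\cdot\gamma)=\varphi_v\cdot J_v(\gamma)\qquad\text{for all }\varphi\in\Out^0.
\label{eq:equivariant}
\end{equation}

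It remains to understand the twisting numbers. A curve may cross the same edge of $T/G$ many times. The next lemma shows that an automorphism twists all these crossings by nearly the same amount.

\begin{lemma}
Let $c,c',c''$ be neighbours of a non-cyclic vertex $v$, with $c',c''\neq c$. Then
\[\sup_{\varphi\in\Aut^0}|\tw(\varphi c;\varphi c',\varphi c'')|<\infty.\]
\label{lem:bounded twist}
\end{lemma}
\begin{proof}
If $v$ is rigid, then $(\varphi c,\varphi c',\varphi c'')$ is a $G$-translate of $(c,c',c'')$, and the twisting number is constant.

Suppose that $v$ is hanging. After composing with an inner automorphism, we may assume that $\varphi$ fixes the edge $e=(c,v)$. Then $\varphi$ fixes $b=b_e$. Fix a hyperbolic metric on $\Sigma_v$ with geodesic boundary, and write $B_x$ for the boundary line of $\widetilde\Sigma_v$ corresponding to a neighbour $x$ of $v$.

The boundary lines other than $B_c$ have disjoint orthogonal projections to $B_c$. We order them by these projections, in the direction of translation of $b$. This is also the order in which they occur on the boundary circle of the compactification of $\widetilde\Sigma_v$. Choose $m$ such that
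\[b^{-m}B_{c'}<B_{c''}<b^mB_{c'}.\]
The restriction of $\varphi$ to $G_v$ is induced by a lifted homeomorphism of $\widetilde\Sigma_v$. This lift sends $B_x$ to $B_{\varphi x}$ and commutes with $b$. It therefore fixes both endpoints of $B_c$ and preserves the order. Hence
\[b^{-m}B_{\varphi c'}<B_{\varphi c''}<b^mB_{\varphi c'}.\]
So the projections of $B_{\varphi c'}$ and $B_{\varphi c''}$ to $B_c$ lie in an interval whose length is bounded independently of $\varphi$.

Finally, fix a $G_v$-equivariant quasi-isometric embedding $\widetilde\Sigma_v\to X$. It takes each $B_x$ to within uniformly bounded Hausdorff distance of $A_x$. Quasi-isometric embeddings between hyperbolic spaces commute, up to bounded error, with projections to uniformly quasi-convex sets. Therefore $p(c,\varphi c')$ and $p(c,\varphi c'')$ are a bounded distance apart, and (a) completes the proof.
\end{proof}

For each representative cyclic vertex $c$ and each $e=(c,v)\in E_c$, fix a neighbour $c_e\neq c$ of $v$. Given $\varphi\in\Aut^0$, define the \emph{twist coordinate} $\theta(\varphi)\in\Lambda$ by
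\[\theta_{e'}(\varphi)-\theta_e(\varphi)=\tw(\varphi c;\varphi c_e,\varphi c_{e'})\qquad\text{for }e,e'\in E_c.\]
This is consistent by \eqref{eq:cocycle}, and it depends only on the outer class of $\varphi$.

Next let $\gamma$ be a multicurve. Each passage of a component through a cyclic vertex, in one period of its axis, will be called a \emph{turn}. A turn $\tau$ has the weight $a_\tau$ of its component. It takes place at a translate of some representative $c_\tau$, and it enters and leaves along translates of edges $e_\tau^-,e_\tau^+\in E_{c_\tau}$. Define a seminorm on $\Lambda\otimes\R$ by
\[\|t\|_\gamma=\sum_\tau a_\tau\,\ell(z_{c_\tau})\,|t_{e_\tau^+}-t_{e_\tau^-}|.\]
Its kernel is a rational subspace which does not depend on $\ell$. The codimension of the kernel in the summand belonging to $c$ is $r_c(\gamma)$.

\begin{prop}
For $\varphi\in\Out^0$ and $\kappa\in K$ we have $\theta(\varphi\kappa)=\theta(\varphi)+n(\kappa)$. Moreover, every multicurve $\gamma$ satisfies
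\begin{equation}
\ell(\varphi\cdot\gamma)=\sum_v\ell(\varphi_v\cdot J_v(\gamma))+\|\theta(\varphi)\|_\gamma+O_\gamma(1)\qquad\text{for all }\varphi\in\Out^0.
\label{eq:coordinates}
\end{equation}
\label{prop:coordinates}
\end{prop}
\begin{proof}
Fix $c$, and represent $\kappa$ by an automorphism with $g_c=1$. Then $\kappa c=c$, and $\kappa c_e=z_c^{n_e}c_e$ for $e\in E_c$. So $\varphi\kappa c=\varphi c$ and $\varphi\kappa c_e=z_{\varphi c}^{n_e}\varphi c_e$. The first claim now follows from \eqref{eq:cocycle}.

By linearity it suffices to prove \eqref{eq:coordinates} for the class of one element $g$. If $g$ is a non-peripheral element of a hanging group, then \eqref{eq:coordinates} holds with no error. Any other elliptic class is fixed by $\Out^0$, and \eqref{eq:coordinates} is again clear.

Let $g$ be hyperbolic, with axis as in Lemma \ref{lem:length}. We apply that lemma to $\varphi(g)$, whose axis has the cyclic vertices $\varphi c_i$. If the vertex between $c_{i-1}$ and $c_i$ is rigid, then $d(A_{\varphi c_{i-1}},A_{\varphi c_i})$ does not depend on $\varphi$. By Lemma \ref{lem:arc} and \eqref{eq:equivariant}, the remaining distances add up to $\sum_v\ell(\varphi_v\cdot J_v(g))+O_g(1)$.

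Now consider the turn at $c_i$. Translating, we may assume that $c_i$ is a representative $c$. The turn enters along $z_c^{m^-}e^-$ and leaves along $z_c^{m^+}e^+$, for some $e^\pm\in E_c$ and $m^\pm\in\Z$. Put $c^\pm=z_c^{m^\pm}c_{e^\pm}$. The vertices $c$, $c_{i-1}$ and $c^-$ have a common neighbour, and so do $c$, $c_{i+1}$ and $c^+$. Lemma \ref{lem:bounded twist} and \eqref{eq:cocycle} therefore give
\begin{align*}
\tw(\varphi c;\varphi c_{i-1},\varphi c_{i+1})&=\tw(\varphi c;\varphi c^-,\varphi c^+)+O_g(1)\\
&=\theta_{e^+}(\varphi)-\theta_{e^-}(\varphi)+m^+-m^-+O_g(1).
\end{align*}
The integers $m^\pm$ do not depend on $\varphi$, and $\ell(z_{\varphi c})=\ell(z_c)$. So the twisting terms add up to $\|\theta(\varphi)\|_g+O_g(1)$.
\end{proof}

By Lemma \ref{lem:twists} and the first claim, $\theta$ maps each coset of $K$ bijectively onto $\Lambda$. Thus the mapping classes $\varphi_v$ and the twist $\theta(\varphi)$ are independent coordinates on $\Out^0$.

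\subsection{Counting curves}
\label{sec:counting}

Fix a multicurve $\gamma_0$, and write $\|\cdot\|=\|\cdot\|_{\gamma_0}$. Let $\Gamma\leq\Out^0$ be a finite-index subgroup whose image in $\prod_v\PMod(\Sigma_v)$ is a product $\prod_v\Gamma_v$. Put
\[K_\Gamma=K\cap\Gamma,\qquad K_0=\{\kappa\in K_\Gamma\mid\kappa\cdot\gamma_0=\gamma_0\},\qquad\JJ=\prod_v\Gamma_v\cdot J_v(\gamma_0).\]
For $\eta=(\eta_v)\in\JJ$, write $\ell(\eta)=\sum_v\ell(\eta_v)$.

\begin{lemma}
The function $\kappa\mapsto\|n(\kappa)\|$ descends to $K_\Gamma/K_0$. There is $c_0>0$, independent of $\ell$, such that
\[|\{\kappa\in K_\Gamma/K_0\mid\|n(\kappa)\|\leq L\}|\sim c_0\prod_c\ell(z_c)^{-r_c(\gamma_0)}\,L^r,\qquad r=\sum_cr_c(\gamma_0).\]
\label{lem:count twists}
\end{lemma}
\begin{proof}
Let $K_1=\{\kappa\in K_\Gamma\mid\|n(\kappa)\|=0\}$. By Proposition \ref{prop:coordinates}, we have
\[\ell(\kappa\cdot\gamma_0)=\|n(\kappa)\|+O_{\gamma_0}(1)\qquad\text{for all }\kappa\in K.\]
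Applying this to the powers of an element of $K_0$ shows that $K_0\leq K_1$. It also shows that the orbit $K_1\cdot\gamma_0$ has bounded length, and so is finite. Hence $K_0$ has finite index in $K_1$.

The group $K_\Gamma/K_1$ is a lattice in the $r$-dimensional quotient of $\Lambda\otimes\R$ by the kernel of $\|\cdot\|$. The number of its points of norm at most $L$ is asymptotic to $L^r$ times the volume of the unit ball, divided by the covolume. The norm is a sum over $c$ of $\ell(z_c)$ times a fixed norm on a summand of dimension $r_c(\gamma_0)$. So the volume of the unit ball is a constant multiple of $\prod_c\ell(z_c)^{-r_c(\gamma_0)}$.
\end{proof}

The next proposition does not require orientability.

\begin{prop}
Let $P(L)$ be the number of pairs $(\eta,\kappa)\in\JJ\times K_\Gamma/K_0$ with $\ell(\eta)+\|n(\kappa)\|\leq L$. There are an integer $k\geq1$, independent of $\ell$, and a constant $C$ such that
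\[kP(L-C)\leq|\{\gamma\in\Gamma\cdot\gamma_0\mid\ell(\gamma)\leq L\}|\leq kP(L+C)\qquad\text{for all }L.\]
\label{prop:reduction}
\end{prop}
\begin{proof}
By \eqref{eq:equivariant}, the map $J=(J_v)\colon\Gamma\cdot\gamma_0\to\JJ$ is equivariant and surjective, and its fibres are unions of $K_\Gamma$-orbits. Since $n(K_\Gamma)$ has finite index in $\Lambda$, there is a finite set $B\subset\Lambda$ such that each coset of $K_\Gamma$ in $\Gamma$ contains an element $\varphi$ with $\theta(\varphi)\in B$. As $K_\Gamma$ is normal in $\Gamma$, each $K_\Gamma$-orbit has the form $\varphi K_\Gamma\cdot\gamma_0$ for such a $\varphi$. The map $\kappa\mapsto\varphi\kappa\cdot\gamma_0$ is a bijection from $K_\Gamma/K_0$ onto this orbit. If the orbit lies over $\eta\in\JJ$, then Proposition \ref{prop:coordinates} gives
\begin{equation}
|\ell(\varphi\kappa\cdot\gamma_0)-\ell(\eta)-\|n(\kappa)\||\leq C,
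\label{eq:fibre}
\end{equation}
with $C$ independent of $\eta$, $\varphi$ and $\kappa$.

In particular, each $K_\Gamma$-orbit over $\eta$ contains a multicurve of length at most $\ell(\eta)+C$. So there are finitely many such orbits. The group $\Gamma$ acts transitively on $\JJ$ and permutes the $K_\Gamma$-orbits, so their number $k$ is the same for every $\eta$. The proposition now follows from \eqref{eq:fibre}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:curves}]
Suppose first that $\Gamma$ is as above. The set $\JJ\times K_\Gamma/K_0$ is a product, and the function defining $P(L)$ is a sum of functions on the factors. Each factor has a counting function asymptotic to $C_jL^{d_j}$ with $C_j>0$. For a visited surface this is Corollary \ref{cor:surface}, for $K_\Gamma/K_0$ it is Lemma \ref{lem:count twists}, and the other factors are single points. The Laplace transforms of the factors multiply, so Karamata's Tauberian theorem gives
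\[P(L)\sim\frac{\prod_jC_j\,d_j!}{(\sum_jd_j)!}\,L^{\sum_jd_j}.\]
Here $\sum_jd_j=d(\gamma_0)$, and $\prod_jC_j$ is $\mm_{\gamma_0}(\ell)$ times a positive constant independent of $\ell$. Proposition \ref{prop:reduction} now gives the theorem for $\Gamma$.

Next let $\Gamma\leq\Out^0$ be any subgroup of finite index. It contains a finite-index subgroup $\Gamma'$ whose image is a product. The orbit $\Gamma\cdot\gamma_0$ is a finite disjoint union of orbits $\Gamma'\cdot\psi\gamma_0$ with $\psi\in\Out^0$. Since $\psi$ acts trivially on $T/G$, the multicurves $\psi\gamma_0$ and $\gamma_0$ visit the same surfaces and have the same numbers $r_c$. We add up the asymptotics for these orbits.

Finally, let $\Gamma\leq\Out(G;\HH)$ have finite index. Choose a finite-index normal subgroup $\Gamma'$ of $\Gamma$ contained in $\Out^0$. Then $\Gamma\cdot\gamma_0$ is a finite disjoint union of sets $\psi\Gamma'\cdot\gamma_0$. Counting such a set with respect to $\ell$ is the same as counting $\Gamma'\cdot\gamma_0$ with respect to $\ell\circ\psi$, which is again a length function. So the previous case applies.
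\end{proof}

\begin{corollary}
Without any assumption on orientability, $|\{\gamma\in\Out(G;\HH)\cdot\gamma_0\mid\ell(\gamma)\leq L\}|$ is bounded by a polynomial in $L$.
\label{cor:polynomial}
\end{corollary}
\begin{proof}
By Proposition \ref{prop:reduction} and the reductions above, it suffices to bound the count for each orbit $\Gamma_v\cdot J_v(\gamma_0)$ with $\Sigma_v$ non-orientable. Homeomorphisms of $\Sigma_v$ lift to orientation-preserving homeomorphisms of the orientation cover. Taking preimages therefore embeds this orbit into a single mapping class group orbit on the cover, and it doubles lengths. The cover has $\chi\leq-2$, so Corollary \ref{cor:surface} applies to it.
\end{proof}

\section{Counting automorphisms}
\label{sec:autos}

The function $\Dil$ is a supremum over all curves. We first approximate it by a maximum over finitely many curves, and then apply Theorem \ref{th:curves} to all weightings of these curves. The approximation rests on the following inequality of Breuillard and Fujiwara.

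\begin{theorem}[{\cite[Theorem 1.4]{BF}}]
Let $X$ be a geodesic Gromov hyperbolic space, and let $\ell$ denote stable length. There is a constant $C$ such that every finite set $S$ of isometries of $X$ admits a point $x\in X$ with
\[\max_{s\in S}d(x,sx)\leq\max_{s,t\in S}\max\{\ell(s),\tfrac12\ell(st)\}+C.\]
\label{th:BF}
\end{theorem}

Apply Lemma \ref{lem:subdivide} to the action defining $\ell'$. This gives a constant $Q$ and, for each $R>2Q$, a finite generating set $S_R$ of $G$ containing $1$. Put $F_R=S_R^2\setminus\{1\}$ and
\[\Dil_R(\varphi)=\max_{g\in F_R}\frac{\ell(\varphi(g))}{\ell'(g)}.\]

\begin{lemma}
For every $\varphi\in\Out(G)$,
\[\Dil_R(\varphi)\leq\Dil(\varphi)\leq\frac{R\,\Dil_R(\varphi)+C}{R-2Q}.\]
Moreover, only finitely many $\varphi$ have $\Dil_R(\varphi)$ below a given bound.
\label{lem:finite max}
\end{lemma}
\begin{proof}
The first inequality is trivial. For $s,t\in S_R$ we have $\ell'(s)\leq R$ and $\ell'(st)\leq2R$. So Theorem \ref{th:BF} gives a point $x\in X$ which every element of $\varphi(S_R)$ moves by at most $R\,\Dil_R(\varphi)+C$. Write $g^m$ as a product of elements of $S_R$ as in Lemma \ref{lem:subdivide}, apply $\varphi$, and let $m\to\infty$. This gives the second inequality.

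A nearest point to $x$ in the quasi-convex orbit $Go$ is moved by at most $R\,\Dil_R(\varphi)+O(1)$. After composing $\varphi$ with an inner automorphism, we may take this point to be $o$. If $\Dil_R(\varphi)$ is bounded, there are then finitely many possibilities for the images of the generators.
\end{proof}

Assume now that all hanging surfaces are orientable, and let $\Gamma\leq\Out^0$ have finite index. Fix $R$, write $F=F_R$, and consider the measures
\[\nu_L=\frac1{L^D}\sum_{\varphi\in\Gamma}\delta_{\frac1L(\ell(\varphi(g)))_{g\in F}}\]
on $[0,\infty)^F$.

\begin{prop}
As $L\to\infty$, the measures $\nu_L$ converge vaguely to $\mm(\ell)\,\nu$. Here $\nu$ is a non-zero Radon measure which does not depend on $\ell$, and $\nu(tA)=t^D\nu(A)$ for all $t>0$ and all Borel sets $A$.
\label{prop:measures}
\end{prop}
\begin{proof}
For $a\in(0,\infty)^F$, let $\gamma_a=\sum_{g\in F}a_g[g]$. By Lemma \ref{lem:finite max}, only finitely many $\varphi$ have $\ell(\varphi\cdot\gamma_a)$ below a given bound. In particular, $\gamma_a$ has finite stabiliser. It also follows that $\gamma_a$ visits every hanging surface and that $\|\cdot\|_{\gamma_a}$ is a norm. Otherwise we could vary one coordinate in \eqref{eq:coordinates} through infinitely many values while keeping the length bounded.

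Thus $d(\gamma_a)=D$ and $\mm_{\gamma_a}(\ell)=\mm(\ell)$. Multiplying the count in Theorem \ref{th:curves} by the order of the stabiliser, we get
\[|\{\varphi\in\Gamma\mid\ell(\varphi\cdot\gamma_a)\leq L\}|\sim c(a)\,\mm(\ell)\,L^D,\]
where $c(a)>0$ does not depend on $\ell$. Note that $c(ta)=t^{-D}c(a)$. Partial summation gives
\[\int e^{-a\cdot x}\,d\nu_L(x)=\frac1{L^D}\sum_{\varphi\in\Gamma}e^{-\ell(\varphi\cdot\gamma_a)/L}\longrightarrow D!\,c(a)\,\mm(\ell)\]
for every $a\in(0,\infty)^F$. By the continuity theorem for Laplace transforms, $\nu_L$ converges vaguely to $\mm(\ell)\nu$, where $\nu$ is the unique Radon measure with Laplace transform $D!\,c(a)$. The homogeneity of $\nu$ follows from that of $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:autos}]
Suppose first that $\Gamma\leq\Out^0$. Let
\[U=\Big\{x\in[0,\infty)^F\ \Big|\ \max_{g\in F}x_g/\ell'(g)\leq1\Big\},\]
and put $c_R=\nu(U)$. Since $\nu$ is non-zero and homogeneous, $c_R$ is positive and the frontier of $U$ in $[0,\infty)^F$ has measure zero. By Proposition \ref{prop:measures},
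\[\frac{|\{\varphi\in\Gamma\mid\Dil_R(\varphi)\leq L\}|}{L^D}=\nu_L(U)\longrightarrow c_R\,\mm(\ell).\]
Let $M(L)=|\{\varphi\in\Gamma\mid\Dil(\varphi)\leq L\}|$. Lemma \ref{lem:finite max} gives
\[\Big(\frac{R-2Q}{R}\Big)^Dc_R\,\mm(\ell)\leq\liminf_{L\to\infty}\frac{M(L)}{L^D}\leq\limsup_{L\to\infty}\frac{M(L)}{L^D}\leq c_R\,\mm(\ell).\]
A single value of $R$ shows that the lower and upper limits are positive and finite. Letting $R\to\infty$ shows that they agree, and that their common value is $\mm(\ell)\lim_Rc_R$. The numbers $c_R$ do not depend on $\ell$.

For general $\Gamma$, write $\Gamma$ as a finite union of cosets $\psi(\Gamma\cap\Out^0)$, and apply the first case to each length function $\ell\circ\psi$.
\end{proof}

\section{Groups with infinitely many ends}
\label{sec:ends}

We now drop the assumption that $G$ is one-ended. The lower bound below is a twisting argument of a familiar kind; compare \cite[Section 4]{DP}.

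\begin{proof}[Proof of Theorem \ref{th:dichotomy}]
Let $g$ represent $\gamma_0$. Suppose that $G$ is free on $a$ and $b$, and let $\HH$ consist of the class of $[a,b]$. Then $G$ is one-ended relative to $\HH$, its JSJ decomposition is a one-holed torus, and $\Out(G;\HH)$ has index two in $\Out(G)$. So $\Out(G)\cdot\gamma_0$ is a union of at most two $\Out(G;\HH)$-orbits, and Theorem \ref{th:curves} applies to each of them.

Suppose that $g$ lies in a one-ended free factor $H$. Then $H$ is quasi-convex and malnormal, and all its automorphisms extend to $G$. By uniqueness of the Grushko decomposition, the images of $H$ under $\Aut(G)$ fall into finitely many conjugacy classes, represented by $\psi_1(H),\dots,\psi_m(H)$. No curve meets two of these. Hence $\Out(G)\cdot\gamma_0$ is the disjoint union of the sets $\psi_j(\Out(H)\cdot[g])$, each of which is a copy of $\Out(H)\cdot[g]$. Part 1 follows by applying Theorem \ref{th:curves} and Corollary \ref{cor:polynomial} to $H$ with the length functions $\ell\circ\psi_j$.

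In the remaining cases, $g$ acts hyperbolically on the Bass--Serre tree of a Grushko decomposition. Choose an edge of its axis, and collapse all other orbits of edges. This gives a splitting $G=A*B$ or an HNN splitting $G=A*\langle t\rangle$ in which $g$ is hyperbolic. Since $G$ is neither cyclic nor free of rank two, we may assume that $A$ is not cyclic. For $u\in A$ we define an automorphism $\varphi_u$ as follows.

If $G=A*B$, let $\varphi_u$ be conjugation by $u$ on $A$ and the identity on $B$. It replaces each syllable $a_i\in A\setminus\{1\}$ of a cyclically reduced form of $g$ by $ua_iu^{-1}$.

If $G=A*\langle t\rangle$, let $\varphi_u$ fix $A$ and send $t$ to $tu$. Take a cyclically reduced form $t^{\varepsilon_1}a_1\cdots t^{\varepsilon_k}a_k$ of $g$, with $\varepsilon_i=\pm1$ and indices read modulo $k$. The syllable $a_i$ is replaced by
\[ua_i,\qquad a_iu^{-1},\qquad ua_iu^{-1},\qquad\text{or}\qquad a_i,\]
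according as $(\varepsilon_i,\varepsilon_{i+1})$ is $(1,1)$, $(-1,-1)$, $(1,-1)$ or $(-1,1)$. In the third case $a_i\neq1$, and the fourth case cannot occur for all $i$.

For both splittings the new word is cyclically reduced, so its conjugacy class determines it up to cyclic permutation. Centralisers of non-trivial elements of $A$ are cyclic. Hence the conjugacy class of $\varphi_u(g)$ confines $u$ to a bounded number of cosets of cyclic subgroups, taken from a finite list depending only on $g$.

Let $u$ range over the ball of radius $\rho$ in a word metric on $A$. This ball has exponentially many elements, because $A$ is a non-elementary hyperbolic group. Cyclic subgroups are undistorted, so each of the above cosets contains $O(\rho)$ of these elements. We obtain exponentially many distinct curves $\varphi_u\cdot\gamma_0$, all of length $O(\rho)$. This proves part 2.
\end{proof}

\end{document}
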